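# Hindman's Theorem with unordered products: a solution of Milliken's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finitely colored infinite group contains a sequence of distinct elements whose finite products, taken in increasing order, have one color. In 1978, Milliken asked whether all orders may be allowed. Golan and Tsaban, who characterized the semigroups with infinite almost-monochromatic subsemigroups, showed that only finitely generated periodic groups can stand in the way.

We prove that a countable residually finite group has Milliken's property exactly when it has an infinite abelian subgroup.

We then construct, for each odd prime $p$, an infinite residually finite $p$-group in which all centralizers of nontrivial elements are finite. Thus Milliken's problem has a negative answer, already for three colors. So does Mann's Problem 11.56 of the Kourovka Notebook.

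**Contents.** 1. Milliken's problem. 2. A coloring by commuting conjugations. 3. Walls and labels. 4. Tame groups and their lines. 5. The Filling Theorem. 6. A residually finite group with finite centralizers.

## 1. Milliken's problem

For distinct elements $a_1,a_2,\dots$ of a semigroup, let $\mathrm{FP}(a_1,a_2,\dots)$ consist of the products $a_{i_1}\cdots a_{i_m}$ with $m\ge1$ and $i_1<\dots<i_m$. If the indices need only be distinct, we obtain the larger set $\widehat{\mathrm{FP}}(a_1,a_2,\dots)$. We call these *FP-sets* and *$\widehat{\mathrm{FP}}$-sets*. A colored set is *almost-monochromatic* if deleting finitely many of its elements leaves a single color.

**Theorem 1.1** (Galvin–Glazer–Hindman; see [GT]). *Every finitely colored infinite group contains a monochromatic FP-set.*

Golan and Tsaban studied how far this extends. They call a semigroup *finitely synchronizing* if, for some finite set $F$, we always have $ab\in\{a,b\}\cup F$.

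**Theorem 1.2** (Golan–Tsaban [GT]). *Let $S$ be an infinite semigroup.*

1. *Every finite coloring of $S$ admits an almost-monochromatic FP-set.*
2. *Every finite coloring of $S$ admits an infinite almost-monochromatic subsemigroup if and only if $S$ contains $\bigoplus_n\mathbb Z_2$ or an infinite finitely synchronizing subsemigroup.*
3. *If some infinite subsemigroup of $S$ has no infinite, finitely generated, periodic subgroup, then every finite coloring of $S$ admits an almost-monochromatic $\widehat{\mathrm{FP}}$-set.*

The $\widehat{\mathrm{FP}}$-sets lie between the FP-sets of (1) and the subsemigroups of (2). Whether the hypothesis of (3) is needed at all is, by [GT], equivalent to the following question.

**Problem 1.3** (Milliken [Mi]). *Does every finitely colored infinite group contain a monochromatic $\widehat{\mathrm{FP}}$-set?*

For finite patterns such as $\{x,y,xy,yx\}$, there are positive results in amenable groups, due to Bergelson–McCutcheon [BM] and Bowen [Bo]. Our first theorem is the counterpart of characterization (2) for unordered products.

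**Theorem 1.4.** *For a countable residually finite group $G$, the following are equivalent:*

1. *Every finite coloring of $G$ admits a monochromatic $\widehat{\mathrm{FP}}$-set.*
2. *Every $4$-coloring of $G$ admits an almost-monochromatic $\widehat{\mathrm{FP}}$-set.*
3. *$G$ has an infinite abelian subgroup.*

*If $G$ has no element of order $2$, the number $4$ may be replaced by $3$.*

Mann asked whether (3) holds for all infinite residually finite groups, or at least for $p$-groups [KM, Problem 11.56]. The problem is recorded as open in [DEF].

**Theorem 1.5.** *For each odd prime $p$, there is an infinite, $2$-generated, residually finite $p$-group in which every nontrivial element has a finite cyclic centralizer.*

The two theorems together solve Milliken's problem, and show that the hypothesis of Theorem 1.2(3) cannot be dropped.

**Corollary 1.6.** *There is an infinite $2$-generated group with a $3$-coloring in which no $\widehat{\mathrm{FP}}$-set is almost-monochromatic.*

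*Remark 1.7 (Attribution).* Constructing periodic groups by successively killing high powers in hyperbolic groups is a method of Gromov and Olshanskii [Ol]. For residually finite periodic groups obtained by killing powers, see [OO]. Our task is to keep every intermediate group residually $p$. The Filling Theorem 5.1, which does this, is a $p$-analogue of the cyclic case of Wise's Malnormal Special Quotient Theorem [Wi]. Wise's theorem does not control the primes involved, and here the prime $2$ must be avoided.

Mapping a group to a graph product by reading labels of walls is an idea of Haglund and Wise [HW]. Our tower of labels is related to the towers of covers in [JS] and [AGS]. Controlling geodesics by chains of well-separated walls follows [CS].

## 2. A coloring by commuting conjugations

In Theorem 1.4, (1) trivially implies (2), and Theorem 1.1 applied to an abelian subgroup gives $(3)\Rightarrow(1)$. For $(2)\Rightarrow(3)$, we may assume that $G=\{g_1,g_2,\dots\}$ is infinite and periodic. Give $G$ its profinite topology, and write $g^t=t^{-1}gt$.

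We construct a partition of $G$ into finite sets $O_n$, and normal subgroups $U_n$ of finite index, with the cosets $bU_n$ ($b\in O_n$) distinct. They define permutations $\sigma_n$ of $G\times G$:
$$\sigma_n(g,s)=(g^b,sb)\quad\text{if }g\in bU_n,\ b\in O_n,$$
and $\sigma_n(g,s)=(g,s)$ if $g\notin O_nU_n$. Let $\Sigma_n=\langle\sigma_1,\dots,\sigma_n\rangle$. Each $\tau\in\Sigma_n$ has the form $\tau(g,s)=(g^t,st)$, where $t=t(\tau,g)$ is locally constant in $g$. In particular, $\Sigma_n$ acts on $G$.

Suppose that $\Sigma_{n-1}$ is finite and abelian, and preserves $F=O_1\cup\dots\cup O_{n-1}$. Let $O_n$ be the $\Sigma_{n-1}$-orbit of the first element outside $F$. Choose $U_n$ so small that, for each $b\in O_n$ and $\tau\in\Sigma_{n-1}$:

* (a) $t(\tau,\cdot)$ is constant on $bU_n$;
* (b) $bU_n\setminus\{b\}$ misses $F\cup O_n$, and misses the finitely many elements $g_l\,(b^i\,t(\tau,b))^{-1}$ with $l\le n$ and $i\in\mathbb Z$.

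Each $\tau\in\Sigma_{n-1}$ permutes the cosets $bU_n$. Since $tb^t=bt$, it commutes with $\sigma_n$. The order of $\sigma_n$ is that of the elements of $O_n$, and $\sigma_n$ fixes each element of $F\cup O_n$. So the recursion continues. Let $\Sigma=\bigcup_n\Sigma_n$.

**Lemma 2.1.** *There is a $4$-coloring of $G$ in which $g$ and $\sigma_ng$ have different colors whenever $\sigma_ng\notin\Sigma_{n-1}g$. If $G$ has no element of order $2$, three colors suffice.*

*Proof.* Identify an orbit with a quotient of the abelian group $\Sigma$. Define a homomorphism $\theta$ from this quotient to $\mathbb R/\mathbb Z$, one generator at a time. If $\sigma_n$ has order $k\ge2$ modulo the earlier generators, only $k\theta(\sigma_n)$ is prescribed, so we may choose $\theta(\sigma_n)\in[\frac14,\frac34]$. Color each point by the half-open quarter of the circle containing its $\theta$-value. If all orders are odd, then $k\ge3$, and we use $[\frac13,\frac23]$ and thirds. ∎

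*Proof of Theorem 1.4.* Suppose that $\widehat{\mathrm{FP}}(a_1,a_2,\dots)$ is almost-monochromatic for this coloring. A *supply* is an infinite set of its elements, written as products on pairwise disjoint sets of indices. Given a supply and a normal subgroup $U$ of index $m$, infinitely many members lie in one coset of $U$. Multiplying them $m$ at a time, and varying the last factor to keep the products distinct, gives a supply inside $U$.

Start with $c_1=a_1$ and the supply $\{a_2,a_3,\dots\}$. Suppose we have $c_k\in O_{n_k}$ and a supply not using the indices of $c_k$. Pass to a supply inside $U_{n_k}$. For all but finitely many of its members $x$, the elements $c_kx$ and $xc_k=\sigma_{n_k}(c_kx)$ have the same color. Hence there is $\tau_k\in\Sigma_{n_k-1}$ such that $\rho_k=\tau_k\sigma_{n_k}$ fixes $c_kx$ for infinitely many members $x$. Keep only those members.

On $c_kU_{n_k}$, the map $\rho_k$ is conjugation by
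$$z_k=c_k\,t(\tau_k,c_k).$$
It preserves this coset and the set $O_{n_k}$, so it fixes $c_k$. Thus $z_k$ commutes with $c_k$ and with the supply. Remove a member $x$ from the supply and put $c_{k+1}=c_kx$, choosing $x$ so that $n_{k+1}>n_k$.

For $i\le k$, we have $c_k\in c_i\,(U_{n_i}\cap C_G(z_i))$, and so $\rho_i(c_k,s)=(c_k,sz_i)$. As the $\rho_i$ commute, so do the $z_i$. It remains to see that the $z_i$ take infinitely many values.

Otherwise, $z_k=g_l$ for some $k$ and some $l\le n_{k-1}$. Let $n<n_k$ be maximal with $c_k\in bU_n$ for some $b\in O_n$. Then $n\ge n_{k-1}\ge l$. The permutations $\sigma_m$ with $n<m<n_k$ fix $(c_k,1)$. Therefore $t(\tau_k,c_k)=b^i\,t(\tau,b)$ for some $i$ and some $\tau\in\Sigma_{n-1}$. Now $c_k=g_l\,(b^i\,t(\tau,b))^{-1}$ and $c_k\ne b$, contradicting (b). ∎

## 3. Walls and labels

The rest of the paper proves Theorem 1.5. Fix an odd prime $p$.

Let $V$ be a finite graph with $d$ vertices. The *star* $\operatorname{st}(v)$ consists of $v$ and its neighbors. The *graph product* $A$ is generated by $V$, subject to $v^p=1$ and the commutation of adjacent vertices. Let $X$ be its Cayley graph with respect to the elements $v^\epsilon$, $0\ne\epsilon\in\mathbb F_p$. If a finite $p$-group $Q$ acts on the graph $V$, then $P=A\rtimes Q$ acts on $X$.

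A *wall* of *type* $v$ is a pair $(v,\,a\langle\operatorname{st}(v)\rangle)$. The coset is its *carrier*. The edge from $a$ to $av^\epsilon$ *crosses* this wall, with *exponent* $\epsilon$. Two walls *meet* if their carriers intersect and their types are equal or adjacent. We use the following standard consequences of the normal form theorem for graph products [Gr, Ge].

**(W1)** The formal sum $\omega(x,y)$ of the walls crossed by a path from $x$ to $y$, with the exponents as coefficients in $\mathbb F_p$, does not depend on the path. A path is geodesic exactly when it crosses no wall twice. The *coordinate* $h(x)$ is the coefficient of the wall $h$ in $\omega(1,x)$.

**(W2)** The coordinate of a wall $e$ is constant on the carrier of $h$ exactly when $e$ does not meet $h$. We then write $e(h)$ for its value. In this case every vertex $x$ satisfies $e(x)=e(h)$ or $h(x)=h(e)$, as one sees by walking from $x$ to the first of the two carriers reached. We say that $e$ *separates* $h$ from $h'$ if it meets neither and $e(h)\ne e(h')$.

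**(W3)** For walls of a geodesic, write $h<h'$ if $h$ is crossed first and does not meet $h'$. This is a partial order, whose covering pairs have distinct nonadjacent types. Each linear extension of it is realized by a geodesic with the same endpoints. If $h<h'$, the walls separating them are the walls $e$ with $h<e<h'$.

**Lemma 3.1.** *For $i=-1,0,1$, let $y_i,z_i$ lie in the carrier of a wall $h_i$, with $y_0$ on a geodesic from $y_{-1}$ to $y_1$. Suppose that, for $i=\pm1$, at most $d$ walls meet both $h_0$ and $h_i$. Then*
$$\operatorname{dist}(y_0,z_0)\le\operatorname{dist}(z_{-1},z_0)+\operatorname{dist}(z_0,z_1)+2d.$$

*Proof.* Suppose that $e(y_0)\ne e(z_0)$. Then $e$ meets $h_0$. By (W1), $e(y_0)=e(y_i)$ for some $i=\pm1$. Unless $e$ meets $h_i$, we get $e(z_i)=e(y_i)\ne e(z_0)$. ∎

We now define finite graphs $V_j$ and *labels* $\lambda_j(h)\in V_j$ of *level* $j$. Let $V_0=V$, and let $\lambda_0$ be the type. Given $\lambda_j$, write $\operatorname{st}_j(h)=\operatorname{st}(\lambda_jh)$. Let $\pi_j(x)\in\mathbb F_p^{V_j}$ be obtained from $\omega(1,x)$ by replacing walls with their labels. Put
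$$\lambda_{j+1}(h)=(\lambda_jh,\ \psi_j^h),\qquad \psi_j^h=\pi_j(x)|_{V_j\setminus\operatorname{st}_j(h)},$$
where $x$ is in the carrier of $h$. Let $V_{j+1}$ be the set of these labels. Declare $(u,\psi)$ and $(u',\psi')$ adjacent if $u,u'$ are adjacent and $\psi,\psi'$ agree on their common domain. By induction, walls that meet have equal or adjacent labels, and so $\psi_j^h$ does not depend on $x$.

The group $P$ acts on each $V_j$, and $\pi_j(gx)=\pi_j(g1)+g\pi_j(x)$. Put
$$N_0=A,\qquad N_{j+1}=\{n\in N_j:\pi_j(n)=0\}.$$
Each $N_j$ is normal in $P$, has $p$-power index, and acts trivially on $V_j$. An element $n\in N_j$ acts on $V_{j+1}$ by adding $\pi_j(n)$ to second coordinates.

For a nonempty finite set $b$ of walls, let $T_j(b)=\bigcap_{h\in b}\operatorname{st}_j(h)$. Call $b$ *rigid* if $T_0(b)$ is a clique, possibly empty.

**Lemma 3.2.**

1. *At all large levels, two distinct walls have distinct labels, and these are adjacent only if the walls meet. In particular, $\bigcap_jN_j=1$.*
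2. *If $b$ is rigid, then $T_j(b)$ is a clique whose members have distinct types. If, moreover, $b$ is the set of walls of a geodesic starting at $x$, then each member of $T_j(b)$ is the label of a wall that has $x$ in its carrier and meets all walls of $b$.*
3. *If $n\in N_1$ fixes the level-$j$ label of each wall in a rigid set, then $n\in N_j$.*

*Proof.* (1) Distinct walls that meet have distinct types. For walls $h,h'$ that do not meet, use induction on the distance between their carriers. We may assume their types are equal or adjacent. Take a shortest path between the carriers, and extend it to a geodesic by edges crossing $h$ and $h'$. By (W3), some wall $e$ satisfies $h<e<h'$. By induction, for large $j$ the label $\lambda_je$ occurs once on the path and lies outside $\operatorname{st}_j(h)\cup\operatorname{st}_j(h')$. So $\psi_j^h$ and $\psi_j^{h'}$ differ there.

(2) Suppose that $T_j(b)$ is a clique, and let $(u,\psi),(u',\psi')\in T_{j+1}(b)$. A label $y\notin\operatorname{st}(u)\cup\operatorname{st}(u')$ is not in $T_j(b)$, so $y\notin\operatorname{st}_j(h)$ for some $h\in b$. Then $\psi(y)=\psi_j^h(y)=\psi'(y)$. Thus $T_{j+1}(b)$ is a clique. Adjacent labels have distinct types. In the geodesic case, for each $v\in T_0(b)$ the wall of type $v$ at $x$ meets all of $b$, and these walls exhaust the available types.

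(3) Suppose that $n\in N_i$ with $1\le i<j$. Then $\pi_i(n)$ is supported on $T_i(b)$, whose members have distinct types. Since $\pi_0(n)=0$, we get $\pi_i(n)=0$. ∎

Let $\hat V=\varprojlim V_j$ and $\hat P=\varprojlim P/N_j$. Elements of $\hat V$ *meet* if they are equal or adjacent at every level. By Lemma 3.2(1), the walls form a subset of $\hat V$, on which meeting keeps its meaning. The functions $\psi_j^f$ are defined for all $f\in\hat V$.

In $\hat V$, say that $e$ *separates* $f$ from $f'$ if it meets neither, and $\psi_j^f,\psi_j^{f'}$ differ at $\lambda_je$ for infinitely many $j$. This relation is $\hat P$-invariant. As $\omega$ has finite support, the elements of $\hat V$ separating two walls are exactly the walls that separate them in the earlier sense. The definition of adjacency gives:

**(W4)** If $f\in\hat V$ meets two walls, it meets every wall separating them.

## 4. Tame groups and their lines

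Let $G\le P$, and let $\hat G$ be its closure in $\hat P$. A *track* is a subpath of a geodesic joining two points of the orbit $G1$.

**Definition 4.1.** $G$ is *tame* if, for some $L\ge1$:

* **(T1)** The vertices of tracks lie in finitely many $G$-orbits.
* **(T2)** The walls of each track of length $L$ form a rigid set. We call such a set a *bead*.
* **(T3)** If two walls of a track are separated by at least $L$ walls, and $g\in\hat G$ carries them to two walls of a track, then $g\in G$.

These conditions persist when $L$ is increased. From now on, $G$ is tame. To *meet a bead* means to meet all of its walls. By Lemma 3.2(2), the elements of $\hat V$ meeting a given bead are walls. They meet pairwise, and there are at most $d$ of them.

We will often argue *by compactness*, in the following sense. By (T1), there are finitely many $G$-orbits of tracks of each length. Consider an implication about a track of bounded length and elements of $\hat V$ or $\hat G$, whose hypotheses are closed conditions. Fix a level $i$. If the hypotheses hold at a sufficiently high level $j$, then the conclusion holds at level $i$. Indeed, counterexamples with $j\to\infty$ would have, after translation, a subsequence with constant track and convergent remaining data.

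**Lemma 4.2.**

1. *If $h<h'$ on a track, then fewer than $L$ walls crossed after $h'$ meet $h$.*
2. *Cut a track into blocks of length $L_1=L^2(d+1)$ and a shorter remainder. There are beads $b_i$, consisting of walls of the $i$th block, such that $h<h'$ whenever $h\in b_i$, $h'\in b_k$ and $i<k$.*

*Proof.* (1) These walls also meet $h'$, and they form a downward closed set among the walls after $h'$. If there were $L$ of them, (W3) would give a bead met by both $h$ and $h'$. Then $h$ would meet $h'$.

(2) Cut the track into stretches of length $d+1$. Each stretch has two walls of the same type. Mark the earlier one. By (1), each marked wall is below the marked wall of one of the next $L$ stretches. So there is an increasing sequence with at least $L$ members in each block. The order interval between its first and last members in a block is consecutive in some linear extension, and thus contains a bead. ∎

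A *string* is a sequence of consecutive beads $b_i$, also viewed as a set of walls.

Fix an infinite cyclic subgroup $C=\langle r\rangle$ that is malnormal in $G$, that is, $C\cap C^g=1$ for $g\notin C$. Its closure $\bar C\cong\mathbb Z_p$ commutes with $r$, so $G\cap\bar C=C$.

**Lemma 4.3.** *Some $z=r^{p^a}\in N_1$ translates a bi-infinite geodesic $Y$ whose finite subpaths are tracks. The set $E$ of walls of $Y$ is $C$-invariant.*

*Proof.* Each $z=r^{p^a}\in N_1$ has the form $u\rho u^{-1}$, with $u\in A$ and $\rho$ shortest in its conjugacy class. The exponent sums of $\rho$ vanish, so no letter of $\rho$ commutes with all of its letters. Hence all powers of $\rho$ are reduced. Among all $a$ and all expressions with this last property, choose one with $u$ shortest. Let $Y$ be the path through $u$ reading the powers of $\rho$.

No wall of a geodesic $[1,u]$ is fixed by a power $z^k\ne1$. Otherwise, write $u=u_1v^\epsilon u_2$ at that wall. Then $z^k$ commutes with $u_1v^\epsilon u_1^{-1}$. As $P$ is residually $p$, so does $z^{k'}$, where $k'$ is the $p$-part of $k$. Then $u_1u_2$ is a shorter conjugator for $z^{k'}$.

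The walls of $Y$ have infinite $z$-orbits as well. Thus, given a subpath $[y,y']$ of $Y$, for large $n$ the three paths
$$z^{-n}\to z^{-n}u\to y,\qquad [y,y'],\qquad y'\to z^nu\to z^n$$
cross disjoint sets of walls. Replacing the outer two by geodesics shows that $[y,y']$ is a track.

Finally, $\omega(z^{-n}ry,z^nry)-\omega(z^{-n}y,z^ny)=(z^n-z^{-n})\,\omega(y,ry)$. On the right, each wall of $E\cup rE$ has coefficient $0$ for large $n$. So $rE=E$. ∎

List the walls of $Y$ in order as $e_i$ ($i\in\mathbb Z$), with $ze_i=e_{i+\ell}$. A *line* is a set $gE$ with $g\in G$, and $gY$ is an *axis* of it. Statements about $E$ apply to all lines by translation. The closure of $E$ is $\bar E=\bar CE=\overline{\langle z\rangle}E$. A *limit line* is a set $g\bar E$ with $g\in\hat G$.

A wall is *parallel* to a line if it meets all walls of the line. There are at most $d$ such walls, and they meet pairwise. Their types do not occur on the line, since $\rho^2$ is reduced. Let $E^+$ consist of $E$ and the walls parallel to it.

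**Lemma 4.4.** *There is $M$ such that:*

1. *If $f\in\hat V$ meets $e_i$ and $e_k$, with $|i-k|\ge M$, then $f$ is a wall parallel to $E$. In particular, $e_i<e_k$ when $k-i\ge M$.*
2. *Suppose that a limit line $g\bar E$ contains two walls of a track that are separated by at least $L$ walls. Then $g\in g_0\bar C$ for some $g_0\in G$, and both walls lie in the line $g_0E$. This line depends only on $g$.*
3. *If $g\in G\setminus C$, then $E$ and $gE$ share at most $M$ walls.*

*Proof.* (1) As $e_i<ze_i$, Lemma 4.2(1) and periodicity give $M_0$ with $e_i<e_k$ whenever $k-i\ge M_0$. By (W4), if $M$ is large then $f$ meets $\max(L,\ell)$ consecutive walls of $Y$. By Lemma 3.2(2), $f$ is a wall whose carrier contains a vertex of $Y$. Its type commutes with every letter of $\rho$, so its carrier contains $Y$.

(2) Call the two walls $c,c'$. After changing $g$ within $g\bar C$, we have $g^{-1}c=e$ and $g^{-1}c'=\zeta e'$, with $e,e'\in E$ and $\zeta\in\overline{\langle z\rangle}$. Only finitely many elements separate $e$ from $\zeta e'$. Neither $e$ nor $\zeta e'$ has the type of a parallel wall, so each meets only finitely many walls of $E$.

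Take $y\in Y$ in the carrier of $e$, and put
$$\delta_j=\pi_j(\zeta y)-\pi_j(y),\qquad \mu_j=\pi_j(zy)-\pi_j(y).$$
Fix $h\in E$. By the previous paragraph, for large $n$ and then large $j$, the vector $\delta_j$ vanishes at the labels of $z^{\pm n}h$. Since $z$ and $\zeta$ commute,
$$z\delta_j-\delta_j=\zeta\mu_j-\mu_j.$$
Sum the values of both sides at the labels of $z^ih$, for $-n<i\le n$. The left side telescopes to $0$. The term $\mu_j$ contributes the exponent of $h$ on $Y$, which is nonzero. So $\zeta\mu_j$ contributes too, for all large $j$, and therefore $h\in\zeta E$.

Thus $\zeta^{-1}E\subseteq E$. By (T3), $\zeta\in G\cap\bar C=C$. Now $g^{-1}$ carries $c,c'$ into $E$, and (T3) gives $g\in G$. The last assertion follows from $G\cap\bar C=C$.

(3) Let $b$ be a tuple of $L$ consecutive walls of $Y$. If $gE$ contains two far apart walls of $E$, it contains all walls separating them, and hence many tuples $z^ab$. Two walls of $g^{-1}z^ab\subseteq E$ are separated by fewer than $L$ walls, so their indices differ by at most $L+2M_0$. Modulo $\langle z\rangle$, there are finitely many such tuples. So, if $M$ is large, $g^{-1}z^{a'}b=z^sg^{-1}z^ab$ for some $s$ and some $a\ne a'$. By Lemma 3.2, $gz^sg^{-1}=z^{a'-a}$, and so $g\in C$. ∎

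**We now enlarge $L$ so that $L>M$.** A bead then lies in at most one line, and a wall meeting it is parallel to that line. Two lines are *$j$-congruent* if they lie in one orbit of $G\cap N_j$.

**Lemma 4.5.** *For all large $j$ there is $m_j$ such that $\lambda_je_i=\lambda_je_k$ exactly when $i\equiv k\pmod{m_j}$. Moreover, $m_{j+1}=pm_j$, and $C\cap N_j$ is generated by $\gamma_j=z^{m_j/\ell}$.*

*Proof.* Suppose that $\zeta e_i=e_k$ with $\zeta\in\overline{\langle z\rangle}$. Then $\zeta$ carries every $z^ae_i$ into $E$, so $\zeta\in\langle z\rangle$ by (T3). By compactness, at large levels equal labels imply $i\equiv k\pmod\ell$. So the label of $e_i$ recurs with an exact period $m_j(i)$. This period is $\ell$ times a power of $p$, depends only on $i \bmod \ell$, and tends to infinity with $j$.

Let $m_j=\max_im_j(i)$. Lemma 3.2(3) gives $C\cap N_j=\langle\gamma_j\rangle$ for large $j$. As $N_j/N_{j+1}$ has exponent $p$, we get $m_{j+1}\le pm_j$.

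Suppose that $m_{j+1}(i)\le m_j$. Choose $k\in[i+M,i+M+\ell]$ with $m_j(k)=m_j$. The label $\lambda_je_k$ lies outside $\operatorname{st}_j(e_i)$ and occurs exactly once between $e_i$ and $e_{i+m_{j+1}(i)}$. So these two walls have different labels at level $j+1$, a contradiction. Hence $m_{j+1}(i)=pm_j$ for all $i$. ∎

**Lemma 4.6.** *For each $k\ge4$, the following holds for all large $j$. If a string $I$ of $k$ beads and a line $E'$ satisfy $\lambda_j(I)\subseteq\lambda_j(E')$, then $I$ lies in a line $j$-congruent to $E'$.*

*Proof.* Each wall of $I$ is separated by a bead from some other wall of $I$. Fix a large level $i_0$. By Lemma 4.4(2) and compactness, $I$ lies in a line $i_0$-congruent to $E'$. We may assume that this line is $E$.

Suppose that $nE'=E$, with $n\in G\cap N_i$ and $i_0\le i<j$. For each $h\in I$, Lemma 4.5 gives $a(h)$ with $\lambda_{i+1}(nh)=\lambda_{i+1}(\gamma_i^{a(h)}h)$. Thus $\pi_i(n)=a(h)\pi_i(\gamma_i)$ outside $\operatorname{st}_i(h)$. Evaluate this at the label of a fixed wall of $E$ that meets no wall of $I$. There $\pi_i(\gamma_i)$ is nonzero, so $a(h)$ has a constant value $a$ modulo $p$. By Lemma 3.2(3), $\gamma_i^{-a}n\in N_{i+1}$. This element also carries $E'$ to $E$, and we continue up to level $j$. ∎

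Two labels of level $j$ are *linked* if they are equal, are adjacent, or both lie in $\lambda_j(E')$ for some line $E'$. Elements of $\hat V$ are linked at all levels exactly when they meet or lie on a common limit line. To *touch* a bead means to be linked to at least one of its walls.

**Lemma 4.7.** *Let $f\in\hat V$ touch the first and last beads of a string $b_s,\dots,b_t$. Suppose that no line with $f$ in its closure contains $k$ beads of the string. Then $f$ meets $b_i$ whenever $s+k<i<t-k$.*

*Proof.* Let $f$ be linked to $h\in b_s$ and to $h'\in b_t$, and suppose that $e\in b_i$ does not meet $f$. By Lemma 4.4(2), a limit line through $f$, $h$ and $e$ would be the closure of a line containing $b_{s+1},\dots,b_{i-1}$. So either $f$ meets $h$, or they lie on a limit line missing $e$. In both cases, $\psi_j^f$ and $\psi_j^h$ agree at $\lambda_je$ for large $j$. The same holds for $h'$. This is impossible, since $e$ separates $h$ from $h'$. ∎

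Compactness usually loses levels. The point of the next lemma is that its hypothesis and conclusion are at the same level.

**Clique Lemma 4.8.** *For each $k\ge4$ there is an odd $k'\ge k$ such that the following holds for all large $J$. Let $f\in V_J$ be linked to all walls of a string of $k'$ beads. Then $f$ is the label of a wall meeting the middle bead, or of a wall on a line containing $k$ beads of the string.*

*Proof.* Put
$$q=(d+1)(k+1),\quad \nu=3M+qL_1,\quad \Delta=(\nu+1)(4L_1+1),\quad k'=4\Delta+5.$$
Let $j=J-1$ and $f=(u,\psi)$. For each wall $h$ of the string, let $x_h$ be the vertex of the track just before $h$.

If $f\notin\operatorname{st}_J(h)$, choose a line $E_h$ carrying both labels. Choose a subpath $\alpha_h$ of its axis, of length at most $m_J/2$, from the vertex before a wall labelled $\lambda_Jh$ to the vertex before a wall labelled $f$. If $f\in\operatorname{st}_J(h)$, let $\alpha_h$ be empty. Write $[\alpha_h]$ for the increment of $\pi_j$ along $\alpha_h$. Then
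$$\psi=\pi_j(x_h)+[\alpha_h]\quad\text{outside }\operatorname{st}(u)\cup\operatorname{st}_j(h).\tag{$*$}$$
By Lemma 4.5, each level-$j$ label on $\alpha_h$ occurs there at most $(p+1)/2<p$ times, with constant exponent. So its coefficient in $[\alpha_h]$ is nonzero.

*Case 1: every $\alpha_h$ has length at most $\Delta$.* Compare $(*)$ for a wall of the first bead and a wall of the last. It follows that all but $2\Delta$ walls of the intermediate beads have labels in $\operatorname{st}(u)$. Such walls occur on both sides of the middle bead $b$. By (W4) and compactness, $f$ meets $b$ at any prescribed level.

Suppose that $h\in b$ and $f\notin\operatorname{st}_J(h)$. The two walls at the ends of $\alpha_h$ are within distance $\Delta$, and have equal or adjacent labels at that prescribed level. By Lemma 3.2(1) they meet, a contradiction. So $f\in T_J(b)$, and Lemma 3.2(2) applies.

*Case 2: some $\alpha_h$ is longer than $\Delta$.* Let $W$ be the set of level-$j$ labels of its first $\Delta$ walls. By Lemma 4.4(1) and compactness, a label whose star contains more than $M$ members of $W$ agrees, at any prescribed level, with a wall parallel to $E_h$. This cannot happen for $u$ or $\lambda_jh$, whose types occur on $E_h$. In a substring of $q$ beads containing $h$, it happens for at most $d$ walls. So this substring contains a string $I$ of $k$ beads with no such wall.

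Let $h'\in I$, and compare $(*)$ for $h$ and $h'$. We find that all but $\nu$ members of $W$ occur on $\alpha_{h'}$. These include the labels of $4L_1$ consecutive walls of $E_h$. By Lemma 4.6, $E_{h'}$ is $j$-congruent to $E_h$. In particular, $\lambda_j(I)\subseteq\lambda_j(E_h)$. By Lemma 4.6 again, $I$ lies in a line $j$-congruent to $E_h$. We may assume that this line is $E$.

Fix a bead $b$ of $I$. For $h'\in b$, translate $\alpha_{h'}$ by an element of $G\cap N_j$ so that it runs along an axis of $E$, from $h'$ to a wall $w(h')$. This wall has level-$j$ label $u$. By $(*)$, $\psi$ agrees with $\psi_j^{w(h')}$ outside $\operatorname{st}_j(h')$.

The walls $w(h')$ differ by powers of $\gamma_j$. Among $(L+1)M+1$ consecutive walls of $E$, one has its label outside $\operatorname{st}(u)$ and outside all $\operatorname{st}_j(h')$ with $h'\in b$. Evaluating there shows that the walls $w(h')$ in fact differ by powers of $\gamma_j^p$. So they have a common level-$J$ label $(u,\psi')$, and $\psi=\psi'$ outside $T_j(b)$. But $T_j(b)$ consists of labels of walls parallel to $E$, so it lies in $\operatorname{st}(u)$. Hence $f=(u,\psi')\in\lambda_J(E)$. ∎

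**Lemma 4.9.** *For large $J$, if $n\in N_J$ and $\pi_J(n)$ is supported on $\lambda_J(E)$, then $\pi_J(n)$ is a multiple of $\pi_J(\gamma_J)$.*

*Proof.* Let $\epsilon_i$ be the exponent of $e_i$ on $Y$, and let $t_i\epsilon_i$ be the coefficient of $\lambda_Je_i$ in $\pi_J(n)$. Take $i_0<\dots<i_p$ with consecutive differences $M$ or $M+1$. It suffices to show that $t_{i_0}=t_{i_1}$.

Let $j=J-1$. The labels $u_s=\lambda_je_{i_s}$ are distinct and pairwise nonadjacent. Let $y\in Y$ be the vertex before $e_{i_0}$. Let $\epsilon_{i_s}\xi_s(x)$ be the coefficient of $u_s$ in $\pi_j(x)-\pi_j(y)$, and put
$$F=(\xi_0-\xi_1)\prod_{s=2}^{p}(\xi_s-s+1).$$
This function is affine in each $\xi_s$, and the level-$J$ label of a wall over $u_s$ records the other $\xi$'s. So, along any edge of $X$ crossing $h$ with exponent $\epsilon$, the function $F$ changes by $\epsilon\,\partial(\lambda_Jh)$, for a fixed function $\partial$ on $V_J$.

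On $Y$, we have $F=-1$ between $e_{i_0+km_J}$ and $e_{i_1+km_J}$ ($k\in\mathbb Z$), and $F=0$ elsewhere. This determines $\partial$ on $\lambda_J(E)$, and gives $F(n)-F(1)=t_{i_1}-t_{i_0}$. The left side is $0$, since $\pi_j(n)=0$. ∎

## 5. The Filling Theorem

**Filling Theorem 5.1.** *Let $G$ be tame, and let $C\le G$ be infinite cyclic and malnormal. For all large $J$ the following holds. Let $K$ be the normal closure in $G$ of $(C\cap N_J)^p$, and let $Q'=G/(G\cap N_J)$. There are a finite $Q'$-graph, with graph product $A'$, and a homomorphism $\Phi\colon G\to A'\rtimes Q'$ with kernel $K$ and tame image. The second coordinate of $\Phi$ is the quotient map.*

The proof occupies this section.

### The homomorphism

Take the graph on $V_J$ in which distinct linked labels are adjacent. Let $A'$ be its graph product, with Cayley graph $X'$. Reading level-$J$ labels, with exponents, along paths from $1$ defines a map $\phi\colon X\to X'$. It is well defined, since it respects the triangles and squares given by the defining relations. It maps the edges of a wall $h$ to edges of a single wall $\phi(h)$, of type $\lambda_Jh$. Put
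$$\Phi(g)=\bigl(\phi(g1),\ g(G\cap N_J)\bigr).$$
Then $\Phi$ is a homomorphism, and $\phi(gx)=\Phi(g)\phi(x)$.

The labels of a line commute in $A'$. So $\Phi(\gamma_J^p)=1$, and $K\le\ker\Phi$. Also, for $e\in E$ the carrier of $\phi(e)$ contains $\phi(Y)$. Hence:

**(Φ)** The images of the walls of a line meet pairwise, and depend only on their level-$J$ labels.

A geodesic from $g_11$ to $g_21$ is a *short track* if no point of $Kg_21$ is closer to $g_11$. Any two points of $\Phi(G)1$ are joined by the image of a short track.

**Lemma 5.2.** *For large $J$, a short track crosses fewer than $p$ walls of a given line with a given level-$J$ label.*

*Proof.* Otherwise, we may assume that it crosses $e_i$ and $e_k$, with $k-i\ge(p-1)m_J$. Let $M'=2M+L$. The track crosses $e_i,e_{i+M'},e_{i+2M'}$, and consecutive ones among these are separated by a bead. By (W4) and Lemma 3.1, it passes within $2M'+2d$ of the vertex $y\in Y$ before $e_{i+M'}$. Likewise it passes near the vertex $y'$ before $e_{k-M'}$.

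Translate the last part of the track by $\gamma_J^{\pm p}$, and reconnect along $Y$. Up to an error independent of $J$, this replaces the length $\delta=\operatorname{dist}(y,y')$ by $|\delta-pm_J|\le\delta-m_J+4M'$. For large $J$ the new path is shorter, a contradiction. ∎

### Stations

Let $k_1$ be the number $k'$ of the Clique Lemma for $k=4$, and put
$$\kappa=5d+2M+14,\qquad R=(\kappa+1)(k_1+1)+2.$$
Let $k_2$ be the number $k'$ for $k=R$. Fix an odd $R'\ge(3R+6d+4)(k_2+1)$, and put
$$D_0=(5R'+3)L_1,\quad R''=(\kappa+3d+6D_0+13)(k_1+1),\quad D_1=R''L_1+D_0,\quad D_2=4D_1^2.$$
None of these constants depends on $J$.

Consider a track with its beads. The beads lying in a given line form a string, and distinct lines give disjoint strings. If such a string has at least $R$ beads, delete its first and last beads, and call the rest a *run* on that line. In each maximal string disjoint from all these long strings, place as many consecutive *plains* as possible, each of $5R'$ beads. A plain has five *parts* of $R'$ beads. The middle beads of parts 2 and 4 are *marked*. No line contains $R$ beads of a plain.

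Runs and plains are *stations*. The *span* of a station is the union of its blocks, and the remaining subpaths are *gaps*. Gaps and spans of plains have length less than $D_0$.

Every wall in the span of a run on $E$ lies in $E^+$. Indeed, it either separates a wall of one deleted bead from a wall of the other, or meets one of these beads.

The *exceptional set* of a run on $E$ is $E^+$. That of a plain consists of the at most $2d$ walls meeting a marked bead. Choose levels $j_0$, $j_1$ and $J$, each sufficiently large in turn, so that the following hold.

* **(F1)** The walls of a track of length at most $D_2$ have distinct level-$j_0$ labels. If two consecutive stations are runs, their lines are not $j_0$-congruent.
* **(F2)** Let $I$ be a string of at most $R''$ beads in a station, and let $E'$ be a line. Count the beads of $I$ having a wall with label in $\lambda_{j_1}(E'^+)$. In a plain there are at most $R+1+d$. In a run whose line is not $j_0$-congruent to $E'$, there are at most $d+2$.
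* **(F3)** Suppose that $f\in V_J$ agrees at level $j_1$ with no exceptional wall of a station. If the station is a run, then $f$ touches at most four beads in each of its strings of at most $R''$ beads. If it is a plain, then $f$ touches beads in at most one of parts 1, 3, 5.
* **(F4)** If a wall is crossed within distance $2D_0$ of the span of a run on $E$, and its label is in $\lambda_J(E)$, then it belongs to $E$.
* **(F5)** Let $h,h'$ be walls of a track of length at most $D_2$, separated by at least $L$ walls. Let $e,e'$ be walls of a track of length at most $D_2$, with the same respective level-$J$ labels. Then $nh=e$ and $nh'=e'$ for some $n\in G\cap N_{j_0}$.

Each of these follows by compactness, as we now check.

For (F1), use Lemma 3.2(1) and $G\cap\bar C=C$. The two lines are determined by a track of bounded length.

For (F2), a limit line containing walls of $b_s$ and $b_t$, with $t\ge s+2$, comes from a line containing all beads in between, by Lemma 4.4(2). The parallel walls account for $d$ more beads.

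For (F3), apply Lemma 4.7 with $k=1$ in a run and with $k=R$ in a plain.

For (F4), let $e\in\bar E$ be a wall of the track. It is not parallel to $E$, so it lies in $E$ if it is in the span. Suppose it is crossed after the span, say. By (W4), it meets walls of at most two of the last four beads of the run. So a bead separates it from some wall of the run, and Lemma 4.4(2) gives $e\in E$.

For (F5), take counterexamples with $(h,h')$ fixed and $(e,e')=g_J(e_*,e'_*)$, where the pair $(e_*,e'_*)$ is fixed and $g_J\to g$. Then $g(e_*,e'_*)=(h,h')$. By (T3), $g\in G$, and $n=g_Jg^{-1}$ works for large $J$.

### Chains

Let $\tau$ be a short track, with stations numbered $1,\dots,s$. For a run on $E$, consider the indices $i$ for which $\tau$ crosses $e_i$. Call such a wall $e_i$ *marginal* if $i$ differs by less than $M$ from the least or the greatest of these indices. The other common walls separate the two extreme ones. So $\tau$ crosses them with their exponents on $Y$, up to one common sign.

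A wall in a bead of a station is *admissible* if:

* it agrees at level $j_1$ with no exceptional wall of a neighboring station; and
* when the station is a run, it agrees at level $J$ with no marginal wall.

**(A)** The level-$J$ label of an admissible wall does not occur in the span of a neighboring run. From the beginning of the previous station to the end of the next, it occurs fewer than $p$ times, always with the same exponent. If a neighbor is missing, we use the end of $\tau$ instead.

The first assertion holds by definition. The second follows from (F1) for a plain, and from (F4) and Lemma 5.2 for a run.

A *chain* is a choice of an admissible wall $h_a$ in each station $a$, with consecutive ones not linked at level $J$. A wall is *good* for a chain if it can replace the chain's wall in its station. Given a line $E_*$, call a station *foreign* unless it is a run on a line $j_0$-congruent to $E_*$.

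**Lemma 5.3.**

1. *For each line $E_*$, there is a chain with $\lambda_{j_1}h_a\notin\lambda_{j_1}(E_*^+)$ for all foreign stations $a$.*
2. *For any chain, each station $a$ contains a string $I_a$ of good walls, with $k_1$ beads in a run and $k_2$ beads in a plain. The image of any such string is rigid in $X'$.*

*Proof.* We count the beads containing a wall that is inadmissible, is linked to an already chosen $h_{a\pm1}$, or violates the condition in (1). Since $h_{a\pm1}$ are admissible, (F3) applies to them.

In a string of at most $R''$ beads of a run, the count is at most
$$2(2d+2)+2M+8+(d+2)=\kappa.$$
In a plain, one of parts 1, 3, 5 is touched by neither $h_{a-1}$ nor $h_{a+1}$. In that part, the count is at most $3(R+1+2d)$. By the choice of $R$ and $R'$, we can pick the walls $h_a$ successively, and then find the strings $I_a$.

By the Clique Lemma, the labels linked to all of $I_a$ lie in $\lambda_J(E^+)$ for a run on $E$. For a plain they lie in $T_J(b)$, where $b$ is the middle bead of $I_a$. In each of these sets, all pairs are linked. ∎

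Fix a chain, and put $H_a=\phi(h_a)$. Let $\alpha_a=H_a(H_{a-1})$ and $\beta_a=H_a(H_{a+1})$. For $\alpha_1$ and $\beta_s$, use the coordinates of the endpoints of $\phi\tau$.

**Lemma 5.4.** *We have $\alpha_a\ne\beta_a$. Along $\phi\tau$, the $H_a$-coordinate equals $\alpha_a$ up to the edge of $h_{a-1}$, and equals $\beta_a$ from the edge of $h_{a+1}$ on. It differs from $\beta_a$ before the edge of $h_a$, and from $\alpha_a$ after it. For $a<b$, the walls $H_a,H_b$ do not meet, $H_a(H_b)=\beta_a$, and $H_b(H_a)=\alpha_b$.*

*Proof.* By (A), between $h_{a-1}$ and $h_{a+1}$ the path crosses $H_a$ at least once and at most $p-1$ times, with constant exponent. This gives $\alpha_a\ne\beta_a$, and the two inequalities on that part of the path. By (W2), for every vertex $x$ of $X'$,
$$H_{a+1}(x)\ne\alpha_{a+1}\ \Rightarrow\ H_a(x)=\beta_a,\qquad H_a(x)\ne\beta_a\ \Rightarrow\ H_{a+1}(x)=\alpha_{a+1}.$$
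Iterating these implications gives the remaining assertions. ∎

**Lemma 5.5.** *The kernel of $\Phi$ is $K$, and $\Phi(G)$ satisfies (T1) and (T2).*

*Proof.* Let $\Phi(g)=1$. After changing $g$ modulo $K$, there is a short track from $1$ to $g1$. Its image is closed, so by Lemma 5.4 it has no station. Its length is then less than $D_0$, and its labels are distinct. So it is empty. As $g\in N_J\le A$, we get $g=1$.

In the rest of this proof, bounds may depend on $J$. Let $\eta$ be a geodesic of $X'$ with the same endpoints as $\phi\tau$. By Lemma 5.4, it crosses $H_1,\dots,H_s$ in order. By Lemma 5.2, the walls $h_a$ cut $\tau$ into pieces of bounded length.

Each wall of the rigid set $\phi(I_a)$ separates $H_{a-1}$ from $H_{a+1}$. Hence at most $|V_J|$ walls meet both $H_{a-1}$ and $H_{a+1}$. Apply Lemma 3.1 in $X'$ to the triples $H_{a-2},H_a,H_{a+2}$. It shows that $\eta$ stays within bounded distance of $\phi\tau$, which gives (T1). It also shows that the walls $H_a$ cut $\eta$ into pieces of bounded length. So every long enough subpath of $\eta$ crosses all walls of some $\phi(I_a)$, which gives (T2). ∎

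### Recovering a group element from its action on walls

**Lemma 5.6.** *$\Phi(G)$ satisfies (T3).*

*Proof.* Let $g$ lie in the closure of $\Phi(G)$. Suppose that it carries two walls of a track of $X'$ to two walls of a track. Let $\mathcal S_1$ and $\mathcal S_2=g\mathcal S_1$ be the sets of walls separating the two pairs, and assume that they are sufficiently large. The pairs are crossed by the images of short tracks $\tau_1$ and $\tau_2$. After multiplying $g$ by an element of $\Phi(G)$, we may assume that it is trivial in $Q'$. It then preserves types in $X'$.

Our main task is to prove the following.

*Claim. After possibly exchanging the tracks and inverting $g$, there is $n\in G\cap N_J$ such that $\Phi(n)$ agrees with $g$ on $\phi(I)$, for some string $I$ of $\tau_1$ as in Lemma 5.3(2).*

Fix a chain on each track. Consider one of the tracks, with its pair of walls $c,c'$ and its set $\mathcal S$. Take a subpath of its image from the carrier of one wall, say $c$, to the carrier of the other. Consider the indices $a$ for which this subpath contains the edges of $h_{a-1}$ and $h_{a+1}$.

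For these indices, $H_a$ meets $c$, meets $c'$, or lies in $\mathcal S$. If $H_b$ meets $c$ and $a<b$, then $H_a$ takes both values $\alpha_a,\beta_a$ on the carrier of $c$, and so meets $c$. A symmetric statement holds for $c'$. Thus the indices split into three consecutive intervals, possibly empty, whose walls respectively meet $c$, lie in $\mathcal S$, and meet $c'$. Call the stations of the middle interval, other than its first and last, *inner*. The *inner part* of the path runs from the first inner chain wall to the last.

Let $a$ be the last index of the first interval. All but $|V_J|$ walls $F\in\mathcal S$ fail to meet one of $H_{a-2},H_a$. Such a wall has coordinate $F(c)$ at the edge of $h_{a-2}$ or of $h_a$. If the interval has fewer than three indices, use the start of the subpath instead. The same argument applies at the other end. Hence the inner part crosses all but $B$ walls of $\mathcal S$, where $B$ depends on $J$ but not on the tracks.

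*Case 1: no inner station of either track has more than $R''$ beads.* Let $s_i$ be the number of inner stations of $\tau_i$. We may assume that $s_1\ge s_2$. The inner parts have lengths at most $s_1D_1$, so $s_1$ is large.

Cut the inner part of $\phi\tau_2$ into at most $\lceil s_1/3\rceil$ pieces of length at most $3D_1$. Together they cross at least $s_1-B$ of the walls $gH_a$, where $a$ is inner on $\tau_1$. So one piece crosses three of them. Let $gH_a=\phi(e)$ and $gH_b=\phi(e')$ be the extreme ones, so that $b\ge a+2$. The piece crosses every $gH_i$ with $a\le i\le b$. Therefore $h_a$ and $h_b$ lie on a track of length at most $D_2$.

By (F5), some $n\in G\cap N_{j_0}$ carries $h_a,h_b$ to $e,e'$. Let $h\in I=I_{a+1}$. Then $nh$ separates $e$ from $e'$, so it lies in the piece. Likewise, $g\phi(h)$ separates $\phi(e)$ from $\phi(e')$, so it equals $\phi(h^*)$ for a wall $h^*$ of the piece. As $\lambda_Jh^*=\lambda_Jh$, (F1) gives $h^*=nh$. By Lemma 3.2(3), $n\in N_J$. This proves the Claim in Case 1.

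*Case 2: some inner station, say of $\tau_1$, is a run with more than $R''$ beads.* Let $E_1$ be its line, and let $I_*$ be a string of $R''$ of its beads. Discard the at most $\kappa$ beads having a wall that is not good. For each remaining wall $h$, the element $g\phi(h)$ separates two members of $\mathcal S_2$. So it equals $\phi(h^*)$ for a wall $h^*$ of $\tau_2$ with $\lambda_Jh^*=\lambda_Jh$. By (Φ), the walls $g\phi(h)$ meet pairwise.

Choose a new chain $(h'_a)$ on $\tau_2$, using Lemma 5.3(1) with $E_*=E_1$. Denote its data by $H'_a,\alpha'_a,\beta'_a$. If $a$ is foreign, then $h'_a$ touches at most four beads of $I_*$, by (F3). On the carriers of the walls $g\phi(h)$ from the other remaining beads, $H'_a$ has a single value $\xi_a$.

Let $a$ be the last foreign index with $\xi_a=\beta'_a$, and let $b$ be the next foreign index. If either does not exist, use the corresponding end of the track. By (F1), at most one station lies between $a$ and $b$. Discard the at most eight beads touched by $h'_a$ or $h'_b$.

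At the edge of each remaining $h^*$, the $H'_a$-coordinate is $\beta'_a$, and the $H'_b$-coordinate is not $\beta'_b$. By Lemma 5.4, this edge lies between $h'_a$ and $h'_{b+1}$. By (A), it is outside the span of station $b+1$ if that station is a run. So, apart from a run between $a$ and $b$, the possible places are at most three gaps, three plains and two foreign runs. By (F1) and (F2), these account for at most $6D_0+2(d+2)$ beads.

Hence there is a run between $a$ and $b$, on some line $E_2$. Discard the beads just counted, and at most $d$ more for walls parallel to $E_2$. By the choice of $R''$, there remains a string $I$ of $k_1$ beads with $h^*\in E_2$ for all $h\in I$. By Lemma 4.6, $nI\subseteq E_2$ for some $n\in G\cap N_J$. By (Φ), $\phi(nh)=\phi(h^*)$ for all $h\in I$. The Claim is proved.

Now $t=\Phi(n)^{-1}g$ is trivial in $Q'$ and fixes each wall of the rigid set $\phi(I)$. Let $N'_1$ denote the group $N_1$ of $A'$. Choose $n'\in G\cap N_J$ with $\Phi(n')\equiv t$ modulo $N'_1$. Then $t$ acts on the level-one labels of $X'$ by adding $\pi_J(n')$. So this vector is supported on the labels linked to all of $I$.

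If $I$ is in a plain, these labels have distinct types in $V$. As $\pi_0(n')=0$, the vector vanishes. If $I$ is in a run, say on $E$, they lie in $\lambda_J(E^+)$. The parallel walls have distinct types that do not occur on $E$, so their coefficients vanish for the same reason. By Lemma 4.9, the vector is then a multiple of $\pi_J(\gamma_J)$. By (Φ), $\Phi(\gamma_J)$ fixes each wall of $\phi(I)$.

Thus, after multiplication by an element of $\Phi(G)$, the element $t$ is trivial modulo $N'_1$ and fixes each wall of a rigid set. By Lemma 3.2(3), it is trivial. Hence $g\in\Phi(G)$. ∎

Lemmas 5.5 and 5.6 prove the Filling Theorem.

## 6. A residually finite group with finite centralizers

We use two known theorems.

**Theorem 6.1** (Osin [Os]; Sun [Su]). *Let $C$ be a maximal virtually cyclic subgroup of a hyperbolic group $G$, and suppose that $C$ is infinite cyclic. Let $D\le C$ have sufficiently large finite index, and let $K$ be its normal closure. Then $G/K$ is hyperbolic and $K\cap C=D$. Moreover, $K$ is the free product of the groups $tDt^{-1}$, with $t$ ranging over some left transversal of $CK$ in $G$.*

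**Theorem 6.2** (Dyer–Scott [DS]). *A group with a free normal subgroup of prime index $q$ is a free product of a free group and groups of the form $\mathbb Z/q\times F_i$, with each $F_i$ free.*

Say that a group has *small centralizers* if each of its elements of prime order has order $p$ and a finite cyclic centralizer. In such a group, an infinite virtually cyclic subgroup has no involution and no nontrivial finite normal subgroup, and so is cyclic. If the group is hyperbolic, each element of infinite order therefore lies in a subgroup $C$ as in Theorem 6.1, and $C$ is malnormal.

The next proof is a homological count, in the spirit of Serre's description of torsion in groups with aspherical presentations.

**Lemma 6.3.** *In Theorem 6.1, suppose that $G$ has small centralizers. Then so does $G/K$. For each element of order $p$ in $G$, the centralizer of its image is the image of its centralizer.*

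*Proof.* Let $S=\langle s\rangle\le G/K$ have prime order $q$, and let $H$ be its preimage in $G$. By Theorem 6.2 and finiteness of centralizers, $H$ is a free product of a free group and some number $c$ of copies of $\mathbb Z/q$. By Theorem 6.1, $K^{\mathrm{ab}}$ is the permutation module $\mathbb Z[G/CK]$. Let $f$ be the number of cosets fixed by $s$.

As $K$ is free, the Lyndon–Hochschild–Serre spectral sequence has two rows. It gives an exact sequence
$$H_2(S;K^{\mathrm{ab}})\to H_3(H)\to H_3(S)\to H_1(S;K^{\mathrm{ab}})\to H_2(H),$$
which reads
$$0\to(\mathbb Z/q)^{(c)}\to\mathbb Z/q\to(\mathbb Z/q)^{(f)}\to0.$$
So $c+f=1$.

If $f=1$, the centralizer of $s$ fixes the unique fixed coset. It is therefore a conjugate of the finite cyclic group $C/D$. We will only use subgroups $D$ of $p$-power index, and the lemma is asserted for those; then $q=p$.

If $c=1$, then $s$ lifts to an element $\tilde s$ of order $q=p$, and all subgroups of order $p$ in $H$ are conjugate under $K$. So each element centralizing $s$ has a lift normalizing $\langle\tilde s\rangle$. This lift centralizes $\tilde s$ modulo $K$, and hence centralizes $\tilde s$. This case applies whenever $s$ is the image of an element of order $p$. ∎

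*Proof of Theorem 1.5.* Let $G_0=A_0=\mathbb Z/p*\mathbb Z/p$ and $Q_0=1$. This group is hyperbolic and has small centralizers.

It is also tame, with $L=1$. Condition (T1) is clear, and a single wall is rigid. For (T3), suppose that $g\in\hat G_0$ carries a wall to a wall. Multiplying on both sides by elements of $G_0$, we may assume that it fixes a wall $(v,\langle v\rangle)$. Then $\pi_0(g)$ is supported on $v$. After multiplication by a power of $v$, Lemma 3.2(3) gives $g=1$.

Enumerate $G_0=\{w_1,w_2,\dots\}$. Suppose that we have a tame group $G_n\le A_n\rtimes Q_n$ that is a hyperbolic quotient of $G_0$, has small centralizers, and maps onto $(\mathbb Z/p)^2$. A finite group with small centralizers is a $p$-group, and is cyclic because its center is nontrivial. So $G_n$ is infinite and, being hyperbolic, has an element of infinite order.

Take the first $w_i$ whose image has infinite order, and let $C$ be the maximal cyclic subgroup containing that image. Choose $J\ge1$ so large that:

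* the Filling Theorem applies;
* Theorem 6.1 applies to $D=(C\cap N_J)^p$, which has $p$-power index in $C$;
* $N_J$ contains no nontrivial image of $w_1,\dots,w_n$.

Put $G_{n+1}=\Phi(G_n)$. By the Filling Theorem and Lemma 6.3, it is tame, hyperbolic, and has small centralizers. The finite $p$-group $Q_{n+1}=G_n/(G_n\cap N_J)$ is a quotient of $G_{n+1}$, and the map $G_n\to Q_n$ factors through it. Since $Q_1$ maps onto $(\mathbb Z/p)^2$, the induction continues.

Let $G$ be the direct limit of the groups $G_n$. It is $2$-generated and periodic, and maps onto every $Q_n$. If $w_i$ is nontrivial in $G$, then it is nontrivial in $Q_{n+1}$ for $n\ge i$. So $G$ is residually finite.

An element $s\in G$ of prime order is the image of an element of the same order in some $G_n$. So this order is $p$, and $G$ is a $p$-group. An element commuting with $s$ already does so at a finite stage. By Lemma 6.3, the centralizer of $s$ is therefore the image of its finite cyclic centralizer in $G_n$. The centralizer of any nontrivial element lies in that of a power of order $p$, and so is finite cyclic too. Finally, $G$ has small centralizers and is not cyclic, so it is infinite. ∎

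Our coloring depends on finite quotients, and on having at least three colors. We leave two questions open.

**Problem 6.4.** *Can two colors suffice in Corollary 1.6? Can the group there be a free Burnside group or a Tarski Monster?*
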